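\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\lep}{|\ln\eps|}
\newcommand{\lri}{|\ln\rho_i|}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Defects of Ginzburg--Landau and Landau--de Gennes Functionals with Unequal Elastic Constants}
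\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider energies of Ginzburg--Landau type whose gradient term is an arbitrary coercive homogeneous integrand, in the regime where the energy is of order $\lep$. In every dimension and codimension, we prove that the rescaled energies $\Gamma$-converge to an anisotropic area functional, with a density given by a cell formula. This removes the assumption of isotropy from the theorems of Jerrard--Soner, Alberti--Baldo--Orlandi and Canevari--Orlandi. For the three-dimensional Landau--de Gennes energy with unequal elastic constants the limit is a multiple of length, so the disclination lines of minimizers solve the same problem as in the one-constant approximation. We compute the line tension when $L_2+L_3\le0$. The lower bound comes from dividing the energy among many ranges of length scales, and estimating each range by a comparison functional with a larger core size.

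\bigskip
\noindent{\bf Keywords:} Calculus of variations, $\Gamma$-convergence, liquid crystals, vortices, flat chains.

\medskip
\noindent{\bf MSC subject classification:} 49J45, 49Q20, 35Q56, 76A15
\end{abstract}

\section{Introduction}

A nematic liquid crystal resists splay, twist and bend with different stiffnesses, and the differences are seldom small. The Landau--de Gennes theory accounts for this with several elastic constants. The state of a sample $\Omega\subset\RR^3$ is a field $\bQ$ of symmetric traceless $3\times3$ matrices, with energy
\begin{equation}\label{LdG}
\int_\Omega \frac12\Big(L_1\,\partial_l\bQ_{ij}\partial_l\bQ_{ij}+L_2\,\partial_j\bQ_{ij}\partial_l\bQ_{il}+L_3\,\partial_l\bQ_{ij}\partial_j\bQ_{il}\Big)+\frac{W(\bQ)}{\eps^2}.
\end{equation}
Here $W=a_0-a_1\tr\bQ^2-a_2\tr\bQ^3+a_3(\tr\bQ^2)^2$, with $a_1,a_2,a_3>0$ and $a_0$ chosen so that $\min W=0$. The potential vanishes on a projective plane, $\{s_*(\nu\otimes\nu-\frac13\mathrm{Id}):|\nu|=1\}$ for some $s_*>0$. Boundary conditions may therefore force defect lines, called disclinations, whose energy is of order $\lep$.

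The asymptotic theory of these lines has been developed in the one-constant approximation $L_2=L_3=0$. We ask what happens without it. Does a disclination have a well-defined energy per unit length as $\eps\to0$, and where do the lines of a minimizer lie? The same questions arise for any Ginzburg--Landau model with anisotropic elasticity, and we answer them in that generality.

Our setting is the following. Let $2\le k\le n$ and $d=n-k$. For $u:A\subset\RR^n\to\RR^m$, let
\[
E_\eps(u;A)=\int_A e_\eps(u),\qquad e_\eps(u)=f(u,\nabla u)+\eps^{-k}W(u).
\]
We assume, for some constants $c,C>0$:
\begin{itemize}
\item[(H1)] $W\in C^2(\RR^m)$, the set $\NN=W^{-1}(0)$ is a smooth closed manifold, and $W\ge c\dist(\cdot,\NN)^2$.
\item[(H2)] $\NN$ is $(k-2)$-connected, and $G=\pi_{k-1}(\NN)$ is nontrivial and Abelian.
\item[(H3)] $f$ is a Borel function, $f(z,t\xi)=t^kf(z,\xi)$ for $t>0$, and $c|\xi|^k\le f(z,\xi)\le C|\xi|^k$.
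\end{itemize}
No symmetry or convexity of $f$ is required. For a smooth bounded domain $\Omega$ and $b\in W^{1-1/k,k}(\partial\Omega;\NN)$, we set
\[
I_\eps(\Omega,b)=\inf\{E_\eps(u;\Omega):\ u\in W^{1,k}(\Omega;\RR^m),\ u=b\text{ on }\partial\Omega\}.
\]

Defects are described by the topological singular set $\bS(u)$ of Canevari and Orlandi \cite{CO1,CO2}, which extends the Jacobian to general targets and is recalled in section 2. Its limits are $d$-dimensional flat chains with coefficients in $G$. They belong to a homology class $\CC(\Omega,b)$ which is determined by $b$.

\begin{defn}
A \emph{vortex} is a map $V(x)=\gamma(x''/|x''|)$, where $\gamma:S^{k-1}\to\NN$ is Lipschitz and $(x',x'')=O^Tx\in\RR^d\times\RR^k$ for some $O\in SO(n)$. Its \emph{type} is the pair $(g,P)$, where $g\in G$ is the class of $\gamma$ and $P$ is the oriented plane $O(\RR^d\times\{0\})$.
\end{defn}

We write $B$ for the unit ball of $\RR^n$, and $\omega_d$ for the volume of the unit ball of $\RR^d$. We prove:

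\begin{thm}\label{main}
Assume (H1)--(H3). For every vortex $V$ the limit
\begin{equation}\label{cell}
\psi(g,P)=\lim_{\eps\to0}\frac{I_\eps(B,V)}{\omega_d\lep}
\end{equation}
exists and depends only on the type of $V$. It is continuous in $P$, and $c|g|\le\psi(g,P)\le C|g|$. For a chain $S$ carried by a rectifiable set $\Sigma$, with multiplicity $g(x)$ and tangent plane $P(x)$, let
\[
\Psi(S;A)=\int_{\Sigma\cap A}\psi(g(x),P(x))\,d\mathcal H^d,\qquad \Psi(S)=\Psi(S;\RR^n).
\]
Then the following holds for all $\Omega$ and $b$ as above.
\begin{enumerate}
\item[{\bf (a)}] If $u_\eps=b$ on $\partial\Omega$ and $E_\eps(u_\eps;\Omega)=O(\lep)$, then along a subsequence $\bS(u_\eps)\to S\in\CC(\Omega,b)$. For any such subsequence and every open $A\subset\RR^n$,
\[
\Psi(S;A)\le\liminf_{\eps\to0}\frac{E_\eps(u_\eps;A\cap\Omega)}{\lep}.
\]
\item[{\bf (b)}] For each $S\in\CC(\Omega,b)$ there are maps $u_\eps$, equal to $b$ on $\partial\Omega$, with $\bS(u_\eps)\to S$ and $E_\eps(u_\eps;\Omega)/\lep\to\Psi(S)$.
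\item[{\bf (c)}] $I_\eps(\Omega,b)/\lep\to\min_{\CC(\Omega,b)}\Psi$. If $E_\eps(u_\eps;\Omega)=I_\eps(\Omega,b)+o(\lep)$ in (a), then $S$ minimizes $\Psi$, and $e_\eps(u_\eps)\,dx/\lep$ converges weakly to the measure $\Psi(S;\cdot)$.
\end{enumerate}
\end{thm}

For \eqref{LdG} we have $G=\mathbb Z_2$, and frame indifference removes the dependence of $\psi$ on the direction of the line.

\begin{thm}\label{nematic}
Let $L=L_2+L_3$, and assume $L_1>0$ and $3L_1+2L>0$. There is $\kappa>0$, depending only on $L_1$, $L$ and $s_*$, such that the energy \eqref{LdG} with Dirichlet datum $b$, divided by $\lep$, $\Gamma$-converges to $\kappa$ times the length on $\CC(\Omega,b)$. The singular sets of minimizers converge, along subsequences, to a chain of least length in $\CC(\Omega,b)$. Moreover,
\begin{gather*}
\kappa=\frac\pi4s_*^2(2L_1+L)\quad\text{if }L\le0,\\
\frac\pi2s_*^2L_1\le\kappa\le\frac\pi4s_*^2\sqrt{2L_1(2L_1+L)}\quad\text{if }L\ge0.
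\end{gather*}
\end{thm}

The hypothesis is the usual ellipticity condition for \eqref{LdG}, so the anisotropy need not be small. Inside $\Omega$, a chain mod 2 of least length is a locally finite union of disjoint straight segments \cite{Fed2}. Thus, to leading order, the elastic constants affect the cost of the disclinations but not the problem which determines their position.

When $f=|\xi|^k/k$, Theorem~\ref{main} is due to Jerrard \& Soner \cite{JS} and Alberti, Baldo \& Orlandi \cite{ABO} for spheres, and to Canevari \& Orlandi \cite{CO2} for general $\NN$. We rely on the latter result for compactness, and for all estimates in which constants do not matter. Finer properties of minimizers are proved by Canevari \cite{Can} and, very recently, by Canevari, Fu \& Wang \cite{CFW1,CFW2}, again for an isotropic gradient term.

With anisotropic elasticity, Contreras \& Lamy \cite{CL1} treat minimizers of bounded energy, which have no line defects. In the logarithmic regime there are two-dimensional results for thin nematic films \cite{BPP} and for data of positive degree \cite{CKP}. An anisotropy given by a metric on the domain, as in \cite{ABS2}, is reduced to the isotropic case by a change of variables. To our knowledge, even the existence of $\lim I_\eps/\lep$ was not known for \eqref{LdG} with $L\ne0$, or for general $f$ with $n=k=2$.

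The difficulty is that the classical lower bounds restrict $u$ to planes, and then to circles around the defect. For anisotropic $f$ the derivatives discarded in this way may lower the energy. Indeed, Contreras \& Lamy \cite{CL2} show that on thick planar annuli the homogeneous vortex of degree $-1$ is not minimizing, even for small anisotropy. The failure of slicing for anisotropic vector problems is also noted in \cite{CGMa}, in the context of dislocations.

Our way around this comes from the analysis of layered superconductors by Alama, Bronsard \& Sandier \cite{ABS}. They cut the logarithm at an intermediate length $s$. The scales below $s$ are accounted for inside a family of excised balls. Outside the balls, an interpolant of the order parameter is estimated through a comparison functional with core size $s$. The two lower bounds involve disjoint sets, so they add.

We make this cut at all scales at once. The excised sets become the level sets $\{H>\lambda\}$ of a maximal function of the energy, and the interpolant becomes a Lipschitz truncation of $u$. The energy lying between two levels controls a comparison functional whose core size $\rho$, after rescaling, is \emph{fixed} as $\eps\to0$. Adding these contributions shows that the cost per logarithmic scale at $\eps$ is asymptotically at least the cost at $\rho$. This forces the limit \eqref{cell} to exist and yields the sharp lower bound, without any information on the optimal profile.

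Several other ideas are borrowed. The selection of a good scale by averaging was used by Conti, Garroni \& M\"uller \cite{CGMu} for a nonlocal model of dislocations. A splitting of scales also appears in the planar homogenization result \cite{ABCDP}. The blow-up arguments follow \cite{FM,BFM}, and the averaged projection in Lemma~\ref{ext} is that of \cite{HL}. We do not treat non-Abelian fundamental groups, and the exact value of $\kappa$ for $L>0$ remains open.

Section 2 recalls the singular set and defines a density $\psi^*$ along subsequences. We prove an upper bound in terms of $\psi^*$ in section 3. The matching lower bound, which also shows that $\psi^*$ does not depend on the subsequence, occupies section 4. In section 5 we study the limit energy and prove Theorem~\ref{nematic}.

\section{Preliminary results}

Unless indicated otherwise, $c$ and $C$ depend only on $n,k,f,W$. We fix $p=k-\frac12$.

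We use flat chains with coefficients in $G$ \cite{Fle}, with the norm $|g|$ of \cite[Section 2.1]{CO2}. This norm is bounded below on $G\setminus\{0\}$. All our chains have finite mass, and so are rectifiable \cite{Wh}. We write $\MM$ for the mass, $\|S\|$ for the mass measure, $\FF$ for the flat norm, and $\FF_U$ for the flat norm relative to an open set $U$.

Let $S_{x,r}$ be the image of $S$ under $x'\mapsto(x'-x)/r$. By rectifiability, at $\|S\|$-a.e.\ $x$ there is a plane with constant multiplicity, $D_x=g(x)[P(x)]$, such that
\begin{equation}\label{blow}
\FF_B(S_{x,r}-D_x)\to0\quad\text{and}\quad\|S_{x,r}\|\rightharpoonup\|D_x\|\qquad\text{as }r\to0.
\end{equation}

By \cite{HL} (see \cite[Section 2.3]{CO2}), there are a compact polyhedral complex $\XX\subset\RR^m$ of dimension $m-k$ and a smooth retraction $\varrho:\RR^m\setminus\XX\to\NN$ with $|\nabla\varrho|\le C/\dist(\cdot,\XX)$. Let $B^*\subset\RR^m$ be a ball centered at $0$, so small that the maps $\varrho_y=\varrho(\cdot-y)|_\NN$, $y\in B^*$, are uniformly bi-Lipschitz diffeomorphisms of $\NN$.

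For $u\in W^{1,k}(U;\RR^m)$ and a.e.\ $y\in B^*$, a $d$-chain $\bS_y(u)$ is defined in \cite{CO1,CO2}. For smooth $u$ it is the set $(u-y)^{-1}(\XX)$, weighted by the homotopy class of $\varrho(u-y)$ around it. It depends locally on $u$, and commutes with translations and dilations. There are constants $\delta_0,C_0$ such that it vanishes in any open set where $\dist(u,\NN)<\delta_0$, and is unchanged when $u$ is composed with the projection onto the ball $\{|z|\le C_0\}$. We take this ball to contain the unit neighborhood of $\NN$. For Borel sets $A$, and smooth bounded $U$,
\begin{gather}
\int_{B^*}\|\bS_y(u)\|(A)\,dy\le C\int_A|\nabla u|^k,\label{mass}\\
\int_{B^*}\FF_U(\bS_y(u)-\bS_y(v))\,dy\le C_U\int_U\min\{1,|u-v|\}\,(|\nabla u|+|\nabla v|)^{k-1}.\label{flat}
\end{gather}
The first estimate is property (P$_2$) of \cite{CO2}. The second is \cite[Theorem 3.1]{CO1}, applied to the projected maps. We write $\bS(u_\eps)\to S$ when $\int_{B^*}\FF(\bS_y(u_\eps)-S)\,dy\to0$.

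Given $b$, the class $\CC(U,b)$ consists of the chains $\bS_y(w)+\partial R$, where $w$ has trace $b$ and $R$ is supported in $\overline U$. It does not depend on $w$, nor on $y$ outside a null set. If $V$ is a vortex of type $(g,P)$, we set $D_V=g[P]$. Orientations are chosen so that $D_V\res B\in\CC(B,V)$.

\begin{thm}[{\cite[Theorem C and Proposition D]{CO2}}]\label{CO}
Let $E^0_\eps$ be the energy with $f=|\xi|^k/k$, and let $U$ be a smooth bounded domain.
\begin{enumerate}
\item[{\bf (a)}] If $u_\eps=b$ on $\partial U$ and $E^0_\eps(u_\eps;U)=O(\lep)$, then along a subsequence $\bS(u_\eps)\to S\in\CC(U,b)$, and $\|S\|(A)\le\liminf E^0_\eps(u_\eps;A\cap U)/\lep$ for every open $A\subset\RR^n$.
\item[{\bf (b)}] For each $S\in\CC(U,b)$ there are $u_\eps$ with trace $b$ such that $\bS(u_\eps)\to S$ and $\limsup E^0_\eps(u_\eps;U)/\lep\le\MM(S)$.
\item[{\bf (c)}] If $E^0_\eps(u_\eps;U)=O(\lep)$, with no boundary condition, there are a subsequence and a chain $S$ of finite mass with $\int_{B^*}\FF_U(\bS_y(u_\eps)-S)\,dy\to0$.
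\end{enumerate}
\end{thm}

Since $cE^0_\eps\le E_\eps\le CE^0_\eps$, these statements hold for $E_\eps$ up to constant factors. We also need two ways of modifying chains.

\begin{lem}\label{cut}
Let $\mathcal K$ be $B$ or $(-\frac12,\frac12)^n$, let $0<t_0<t_1\le1$, and let $U\supset t_1\mathcal K$ be open. Given a chain $S$, for all $t$ in a subset of $(t_0,t_1)$ of positive measure there are chains $R,Y$ supported in $t\overline{\mathcal K}$ with
\[
\partial R=S\res t\mathcal K+Y,\qquad\MM(R)\le2\FF_U(S),\qquad\MM(Y)\le\frac{C\,\FF_U(S)}{t_1-t_0}.
\]
\end{lem}

\begin{proof}
Write $S=S'+\partial R'$ in $U$, with $\|S'\|(U)+\|R'\|(U)\le2\FF_U(S)$. Let $R=R'\res t\mathcal K$. For a.e.\ $t$, the chain $Y$ is the slice of $R'$ by $\partial(t\mathcal K)$ minus $S'\res t\mathcal K$. The coarea inequality for slices gives the bound.
\end{proof}

\begin{lem}\label{replace}
Let $B^1,\dots,B^J$ be balls with disjoint closures contained in $U$, and let $U_0=U\setminus\bigcup\overline{B^j}$. Let $Z\in\CC(U,b)$ and $Z_j\in\CC(B^j,b_j)$. Then the class of $U_0$ with boundary data $b,b_1,\dots,b_J$ contains a chain $Y$ with $\MM(Y)\le C\MM(Z-\sum Z_j)$. Consequently,
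\begin{equation}\label{rep}
I_\eps(U,b)\le\sum_jI_\eps(B^j,b_j)+\Big(C\,\MM\big(Z-\textstyle\sum_jZ_j\big)+o(1)\Big)\lep.
\end{equation}
\end{lem}

\begin{proof}
Let $w\in W^{1,k}(U)$ have all the given traces. By locality and \eqref{mass},
\[
Z-\sum Z_j=\bS_y(w|_{U_0})+\partial R,
\]
with $R$ supported in $\overline U$. Let $\pi$ be the identity on $\overline{U_0}$. In $B^j$, let it be the radial projection onto $\partial B^j$ from a point $x_j$ of the concentric ball of half the radius.

Since $d+1<n$, the function $|x|^{-d-1}$ is locally integrable. Averaging over the $x_j$, as in the deformation theorem \cite[4.2]{Fed}, we find centers for which $\MM(\pi_\#R)<\infty$, $\partial\pi_\#R=\pi_\#\partial R$, and $Y=\pi_\#(Z-\sum Z_j)$ satisfies the mass bound. Then $Y=\bS_y(w|_{U_0})+\partial\pi_\#R$ lies in the required class. Theorem~\ref{CO}(b), applied to $Y$ in $U_0$, gives \eqref{rep}.
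\end{proof}

\begin{lem}\label{cellprop}
Let $V,V'$ be vortices.
\begin{enumerate}
\item[{\bf (a)}] For fixed $r\in(0,1]$, $I_\eps(B_r,V)=r^dI_\eps(B,V)+o(\lep)$.
\item[{\bf (b)}] $\limsup_{\eps\to0}|I_\eps(B,V)-I_\eps(B,V')|/\lep\le C\|D_V-D_{V'}\|(B)$. If $V,V'$ are built from the same $\gamma$ and rotations $O,O'$, the left side is also at most $C|g||O-O'|$.
\end{enumerate}
\end{lem}

\begin{proof}
By scaling, $I_\eps(B_r,V)=r^dI_{\eps/r}(B,V)$, and $I_\eps$ is nonincreasing in $\eps$. This gives one inequality in (a). For the other, cover $P\cap B$, up to measure $\eta$, by finitely many disjoint closed balls contained in $B$, centered on $P$ and with radii $r_j\le r$. Then $\sum r_j^d\le1$, and \eqref{rep} gives
\[
I_\eps(B,V)\le I_{\eps/r}(B,V)+(C|g|\eta+o(1))\lep .
\]
Since $\eta$ is arbitrary, (a) follows.

For (b), apply \eqref{rep} with $Z=D_V\res B$ and $Z_1=D_{V'}\res B_r$, and let $r\to1$. For the second bound, take instead for $Z$ the disk $D_{V'}\res B$ plus the band swept out by its boundary as $O'$ is turned into $O$. The band has mass at most $C|g||O-O'|$.
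\end{proof}

We call a sequence $\rho_i\to0$ \emph{regular} if
\[
\psi^*(V)=\lim_{i\to\infty}\frac{I_{\rho_i}(B,V)}{\omega_d\lri}
\]
exists for every vortex $V$. The group $G$ is countable, so Lemma~\ref{cellprop}(b) and a diagonal argument show that every sequence tending to $0$ has a regular subsequence.

By the same lemma, $\psi^*(V)$ depends only on $D_V$. We also denote it by $\psi^*(D_V)$ or $\psi^*(g,P)$. It is continuous in $P$, it vanishes for $g=0$, and $|\psi^*(g,P)-\psi^*(g',P)|\le C|g-g'|$. The associated functional $\Psi^*$ therefore satisfies
\begin{equation}\label{lip}
\Psi^*(S+S';A)\le\Psi^*(S;A)+C\|S'\|(A).
\end{equation}
We say that $x$ is a \emph{flat point} of $S$ if \eqref{blow} holds and $r^{-d}\Psi^*(S;B_r(x))\to\omega_d\psi^*(D_x)$. Almost every point is flat with respect to $\|S\|$. By differentiation of measures, a Radon measure $\mu$ dominates $\Psi^*(S;\cdot)$ provided that
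\begin{equation}\label{dens}
\liminf_{r\to0}r^{-d}\mu(\overline{B_r(x)})\ge\omega_d\psi^*(D_x)\quad\text{at every flat point $x$.}
\end{equation}

\section{Upper bound}

Throughout this section $(\rho_i)$ is a regular sequence.

\begin{prop}\label{ub}
For each $S\in\CC(\Omega,b)$ there are maps $u_i$ with trace $b$ such that $\bS(u_i)\to S$ and
\[
\limsup_{i\to\infty}\frac{E_{\rho_i}(u_i;\Omega)}{\lri}\le\Psi^*(S).
\]
\end{prop}

By a diagonal argument, it is enough to obtain both conclusions up to an arbitrarily small error. Let $\eta\in(0,\frac12)$.

\begin{proof}[Step 1, Leaving the boundary]
Write $S=S_0+\partial R$, where $S_0=\bS_y(w)$ does not charge $\partial\Omega$. Let $S_1$ be the part of $S_0$ in a neighborhood of $\partial\Omega$ so thin that $\MM(S_1)\le\eta$. Let $\phi_t$ be the flow of a smooth vector field which is supported in this neighborhood and points into $\Omega$ along $\partial\Omega$. For $t>0$,
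\[
S^t:=S_0+\partial(\phi_t)_\#R=S_1+(\phi_t)_\#(S-S_1)
\]
belongs to $\CC(\Omega,b)$ and does not charge $\partial\Omega$. As $t\to0$, we have $\FF(S^t-S)\to0$ by the homotopy formula. The area formula, the continuity of $\psi^*$ and \eqref{lip} give $\limsup\Psi^*(S^t)\le\Psi^*(S)+C\eta$. We may therefore assume that $\|S\|(\partial\Omega)=0$.
\end{proof}

\begin{proof}[Step 2, Flattening]
In this step and the next, $C$ may depend on $\MM(S)$. If $x\in\Omega$ is a flat point and $r\le\eta$ is small enough, then $\overline{B_r(x)}\subset\Omega$ and
\begin{gather*}
\FF_B(S_{x,r}-D_x)\le\eta^2,\qquad\omega_dr^d\psi^*(D_x)\le\Psi^*(S;B_r(x))+\eta r^d,\\
\|S\|(B_r(x))\ge c|g(x)|r^d,\qquad\|S\|\big(\overline{B_r(x)}\setminus B_{(1-\eta)r}(x)\big)\le C\eta|g(x)|r^d.
\end{gather*}
By the Besicovitch covering theorem, finitely many disjoint closed balls of this kind carry all of $\|S\|$ but a mass $\eta$. Call their centers $x_j$ and their radii $r_j$, and let $g_j=g(x_j)$. Then $\sum(1+|g_j|)r_j^d\le C$. Let $D_j$ be the translate of $D_{x_j}$ through $x_j$.

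After rescaling, Lemma~\ref{cut} gives concentric balls $B^j$ with radii in $((1-\eta)r_j,r_j)$, and chains with
\[
\partial R_j=(D_j-S)\res B^j+Y_j,\qquad\MM(Y_j)\le C\eta r_j^d,\qquad\MM(R_j)\le2\eta^2r_j^{d+1}.
\]
Set $Z=S+\sum\partial R_j\in\CC(\Omega,b)$ and $Z_j=D_j\res B^j$. Then
\begin{equation}\label{flatten}
\FF(Z-S)+\MM\Big(Z-\sum Z_j\Big)\le C\eta.
\end{equation}
\end{proof}

\begin{proof}[Step 3, Conclusion]
On $\partial B^j$ we prescribe a vortex $V_j$ centered at $x_j$ whose chain is $D_j$. Inside $B^j$, we let $u_i$ attain $I_{\rho_i}(B^j,V_j)$ up to $o(1)$. Outside the balls, we let $u_i$ be given by Theorem~\ref{CO}(b) for the chain $Y$ of Lemma~\ref{replace}, which has mass at most $C\eta$. By Lemma~\ref{cellprop}(a),
\[
\limsup_{i\to\infty}\frac{E_{\rho_i}(u_i;\Omega)}{\lri}\le\sum_j\omega_dr_j^d\psi^*(D_{x_j})+C\eta\le\Psi^*(S)+C\eta.
\]

By Theorem~\ref{CO}(a), every subsequence of $\bS(u_i|_{B^j})$ has a limit point $T_j\in\CC(B^j,V_j)$, with $\MM(T_j)\le C|g_j|r_j^d$. The difference $T_j-Z_j$ is a boundary in $\overline{B^j}$. The cone construction then gives $\FF(T_j-Z_j)\le C|g_j|r_j^{d+1}$. Together with \eqref{flatten}, this shows that $\limsup_i\int_{B^*}\FF(\bS_y(u_i)-S)\,dy\le C\eta$, and Proposition~\ref{ub} follows.
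\end{proof}

\begin{cor}\label{lsc}
For every vortex $V$,
\begin{equation}\label{ell}
\Psi^*(S)\ge\omega_d\psi^*(V)\qquad\text{for all }S\in\CC(B,V).
\end{equation}
If $A$ is open and $\FF_A(T_j-T)\to0$, then $\Psi^*(T;A)\le\liminf\Psi^*(T_j;A)$.
\end{cor}

\begin{proof}
The first claim is Proposition~\ref{ub} for $\Omega=B$ and $b=V$. For the second, we may assume that the measures $\Psi^*(T_j;\cdot)$ are bounded in $A$ and converge weakly there to some $\mu$.

Let $x\in A$ be a flat point of $T$, let $V$ be a vortex with $D_V=D_x$, and let $\tau\in(0,\frac12)$. For $r$ small, and then $j$ large, $\FF_B((T_j)_{x,r}-D_x)\le\tau^2$. Lemma~\ref{cut} gives $t\in(1-\tau,1)$ and a chain
\[
D_x\res B+\partial R=(T_j)_{x,r}\res B_t+Y+D_x\res(B\setminus B_t)\in\CC(B,V),\qquad\MM(Y)\le C\tau.
\]
By \eqref{ell} and \eqref{lip}, $\omega_d\psi^*(D_x)\le r^{-d}\Psi^*(T_j;B_r(x))+C(1+|g(x)|)\tau$. Letting $j\to\infty$, $r\to0$ and $\tau\to0$ in turn, we obtain \eqref{dens}.
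\end{proof}

\section{Lower bound}

We again fix a regular sequence $(\rho_i)$. In the next theorem $\eps$ tends to $0$ along an arbitrary sequence, \emph{which need not be related to} $(\rho_i)$.

\begin{thm}\label{lb}
Assume that $u_\eps=b$ on $\partial\Omega$, $E_\eps(u_\eps;\Omega)=O(\lep)$ and $\bS(u_\eps)\to S$. Then for every open $A\subset\RR^n$,
\[
\Psi^*(S;A)\le\liminf_{\eps\to0}\frac{E_\eps(u_\eps;A\cap\Omega)}{\lep}.
\]
\end{thm}

\subsection{The cubes}

We first treat the core sizes $\rho_i$ themselves, for maps which are bounded in $W^{1,p}$. This bound allows us to fix the boundary values on a sphere at small cost.

\begin{lem}\label{ext}
Let $v_i:\partial B_t\to\RR^m$ be Lipschitz maps with $|v_i|\le C_0$ and
\[
\sup_i\int_{\partial B_t}|\nabla v_i|^p+\frac{|\nabla v_i|^k+\rho_i^{-k}W(v_i)}{\lri}<\infty.
\]
After passing to a subsequence, for every $\eta>0$ there are $\delta\in(0,\eta)$, a datum $b'\in W^{1-1/k,k}(\partial B_{t+\delta};\NN)$, and maps on $B_{t+\delta}\setminus\overline{B_t}$ with traces $v_i$ and $b'$ whose energy $E_{\rho_i}$ is at most $(\eta+o(1))\lri$.
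\end{lem}

\begin{proof}
Along a subsequence, $v_i\to b$ in $L^p$, where $b\in W^{1,p}(\partial B_t;\NN)$. Let $z_i=v_i-b$. Since $z_i$ is bounded, the $k$-th power of its $W^{1-1/k,k}$ seminorm is estimated, in local charts, by
\[
C\int_{h\in\RR^{n-1},\,|h|\le1}\min\big\{|h|^p\|\nabla z_i\|_p^p,\ \|z_i\|_p^p\big\}\frac{dh}{|h|^{n+k-2}}+C\|z_i\|_p^p.
\]
As $p>k-1$, this tends to $0$ by dominated convergence. The same estimate shows that $b\in W^{1-1/k,k}$.

Extend $b$ to a $W^{1,k}$ map on $\{t<|x|<t+\frac\delta2\}$, by restricting one fixed extension, and reflect it in the radial variable. The resulting map has outer trace $b'(x)=b(tx/|x|)$ on $\partial B_{t+\delta}$, and its gradient tends to $0$ in $L^k$ as $\delta\to0$. Add to it an extension of $z_i$ which vanishes on $\partial B_{t+\delta}$ and tends to $0$ in $W^{1,k}$. We obtain maps $w_i$ on the shell, with traces $v_i$ and $b'$, such that $\limsup_i\int|\nabla w_i|^k$ is as small as we wish.

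Write $\rho=\rho_i$, and for $y\in B^*$ define
\[
\Pi_y(z)=\min\{1,\dist(z-y,\XX)/\rho\}\ \varrho_y^{-1}(\varrho(z-y)).
\]
This map is bounded, fixes $\NN$ for small $\rho$, and takes values in $\NN$ unless $\dist(z-y,\XX)<\rho$. Its local Lipschitz constant is at most $C/\max\{\rho,\dist(z-y,\XX)\}$. Since $\XX$ has codimension $k$, Fubini's theorem gives
\begin{equation}\label{proj}
\int_{B^*}E_\rho(\Pi_y\circ w_i)\,dy\le C|\ln\rho|\int|\nabla w_i|^k+O(1).
\end{equation}
We place $\Pi_y\circ w_i$ in the shell $\{t+\rho<|x|<t+\delta\}$ by an affine change of the radial variable.

In the remaining layer $\{t<|x|<t+\rho\}$ we interpolate linearly in $|x|$ between $v_i$ and $\Pi_y\circ v_i$. For $|z|\le C_0$ we have $|\Pi_y(z)-z|\le C\dist(z,\NN)$. On bounded sets, $W$ is comparable to $\dist(\cdot,\NN)^2$. Hence the energy of the layer, integrated over $y$, is at most
\[
C\rho\int_{\partial B_t}|\ln\rho|\,|\nabla v_i|^k+\rho^{-k}W(v_i)=O(\rho|\ln\rho|^2).
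\]
We conclude by choosing, for each $i$, a point $y$ at which the total energy does not exceed its mean.
\end{proof}

\begin{prop}\label{local}
Let $U$ be a smooth bounded domain and let $M,\sigma>0$. The following holds for all large $i$. If $v$ is Lipschitz on $U$ and
\[
|v|\le C_0,\qquad\int_U|\nabla v|^p\le M,\qquad E_{\rho_i}(v;U)\le M\lri,
\]
then there is a chain $T$ with
\[
\int_{B^*}\FF_U(\bS_y(v)-T)\,dy\le\sigma,\qquad\Psi^*(T;U)\le\frac{E_{\rho_i}(v;U)}{\lri}+\sigma.
\]
\end{prop}

\begin{proof}
Suppose that $v_i$ are counterexamples along a subsequence. By Theorem~\ref{CO}(c), we may assume that $\bS(v_i)$ converges in $U$ to a chain $T$, and that $e_{\rho_i}(v_i)\,dx/\lri\rightharpoonup\mu$ in $U$. We reach a contradiction if we prove \eqref{dens} for $T$ and $\mu$.

Let $x\in U$ be a flat point, which we take as the origin, and let $V$ be a vortex with $D_V=D:=D_x$. Fix $\tau\in(0,\frac12)$, and $r$ so small that $\FF_B(T_{x,r}-D)\le\tau^2$. By Lemma~\ref{cut} and Fatou's lemma, there is $t\in((1-\tau)r,r)$ with three properties:
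\begin{itemize}
\item $\mu(\partial B_t)=0$;
\item a subsequence of $v_i|_{\partial B_t}$ satisfies the hypothesis of Lemma~\ref{ext};
\item the class $\CC(B_r,V)$ contains a chain $Z=T\res B_t+Y+D\res(B_r\setminus B_t)$ with $\MM(Y)\le C\tau r^d$.
\end{itemize}

Let $\eta<r-t$, and extend $v_i|_{B_t}$ to $B_{t+\delta}$ by Lemma~\ref{ext}. Along the subsequence,
\[
I_{\rho_i}(B_{t+\delta},b')\le(\mu(B_t)+\eta+o(1))\lri .
\]
By Theorem~\ref{CO}(a), the singular sets of the extended maps have a limit point $T'\in\CC(B_{t+\delta},b')$. It agrees with $T$ in $B_t$. Applying the lower bound of that theorem in $\{|x|>t'\}$ and letting $t'\uparrow t$, we get $\MM(T'-T\res B_t)\le C\eta$.

Thus $\MM(Z-T')\le C(1+|g(x)|)\tau r^d+C\eta$. From \eqref{rep} and Lemma~\ref{cellprop}(a),
\[
\omega_dr^d\psi^*(D)\le\mu(B_r)+C(1+|g(x)|)\tau r^d+C\eta.
\]
Letting $\eta$, $r$ and $\tau$ tend to $0$ in this order gives \eqref{dens}.
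\end{proof}

\subsection{A comparison functional}

Let $u\in W^{1,k}_{loc}(\RR^n;\RR^m)$ be equal to a point of $\NN$ outside some ball. Let $H$ be the Hardy--Littlewood maximal function of $|\nabla u|+\eps^{-1}W(u)^{1/k}$. Then
\begin{equation}\label{HL}
e_\eps(u)\le CH^k\ \text{ a.e.},\qquad\int_{\RR^n}H^k\le CE_\eps(u;\RR^n).
\end{equation}
For $\lambda>0$ we define the excised set $\BB_\lambda$, and a measure of its size:
\[
\BB_\lambda=\{H>\lambda\},\qquad a(\lambda)=\lambda^{k-p}\int_{\BB_\lambda}H^p\ \ge\ \lambda^k|\BB_\lambda|.
\]

Outside $\BB_\lambda$ and a null set, $u$ is $C\lambda$-Lipschitz (see \cite{AF}) and
\begin{equation}\label{near}
\dist(u,\NN)\le C(\eps\lambda)^{k/2}.
\end{equation}
So for $\eps\lambda$ small there is a $C\lambda$-Lipschitz map $u^\lambda$ on $\RR^n$, with $|u^\lambda|\le C_0$, which equals $u$ a.e.\ outside $\BB_\lambda$. It satisfies $|\nabla u^\lambda|\le CH$ a.e.

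The next proposition is the main step. It bounds from below the energy lying between two levels of $H$, by regarding the finer truncation as a competitor for a functional with a larger core size.

\begin{prop}\label{window}
For every $\eta\in(0,1)$ there are $K\ge1$, $\rho\in(0,1/K)$ and $c_0>0$ with the following property. Let $u$ be as above, let $A$ be open and bounded, and let $\lambda>0$. Set
\begin{gather*}
\Lambda=\frac{\lambda}{K\rho},\qquad\ell=\frac K\lambda,\qquad A_\ell=\{x\in A:\dist(x,\partial A)>\sqrt n\,\ell\},\\
\LL(\lambda)=\frac{E_\eps(u;A\cap\BB_\lambda\setminus\BB_\Lambda)}{|\ln\rho|},\qquad\Theta(\lambda)=\LL(\lambda)+a(\lambda)+a(\Lambda).
\end{gather*}
If $\eps\Lambda\le c_0$, then for every $y$ in a set filling at least half of $B^*$ there is a chain $T$ with
\[
\Psi^*(T;A_\ell)\le\LL(\lambda)+\eta\,\Theta(\lambda),\qquad\FF(T-\bS_y(u^\lambda))\le\ell\,\Theta(\lambda).
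\]
\end{prop}

\begin{proof}
We introduce parameters $\tau,K,\sigma,M,\rho$, to be fixed in this order, with $\tau<\frac14$ and $\rho$ one of the $\rho_i$.

Dilating by $1/\ell$ multiplies $\LL$, $a$ and $\Psi^*$ by $\ell^{-d}$, and the mass of $(d+1)$-chains by $\ell^{-d-1}$. We will bound the flat distance by such a mass, so we may assume that $\ell=1$. Then $\lambda=K$, $\Lambda=1/\rho$ and $\eps\le c_0\rho$. We write
\[
w=u^\lambda,\qquad v=u^\Lambda,\qquad a=a(\lambda),\qquad a'=a(\Lambda).
\]
Thus $|\BB_\lambda|\le K^{-k}a$ and $|\BB_\Lambda|\le\rho^ka'$. We take $c_0\le1$ so small that, by \eqref{near}, $\dist(w,\NN)\le\delta_0/2$ a.e.\ outside $\BB_\lambda$.

\medskip\noindent\emph{Step 1, The grid.} The chain $\bS_y(w)$ is carried by $\{\dist(w,\NN)\ge\delta_0\}$. By \eqref{mass}, for every Borel set $F$,
\begin{equation}\label{coarse}
\int_{B^*}\|\bS_y(w)\|(F)\,dy\le CK^k|F\cap\BB_\lambda|.
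\end{equation}
Consider a grid of open unit cubes $Q$. We write $tQ$ for the concentric dilate of $Q$, and $\mathcal M$ for the complement of the union of the cubes $(1-2\tau)Q$. By averaging over translations of the grid, we may assume that $|\mathcal M\cap\BB_\lambda|\le2n\tau|\BB_\lambda|$.

Call a cube $Q\subset A$ \emph{active} if $\dist(w,\NN)\ge\delta_0$ somewhere in $\overline Q$. The other cubes in $A$ carry no part of $\bS_y(w)$. Since $w$ is $CK$-Lipschitz, an active cube satisfies $|Q\cap\BB_\lambda|\ge cK^{-n}$. The number $J$ of active cubes is therefore at most $CK^da$.

\medskip\noindent\emph{Step 2, The energy of the active cubes.} Outside $\BB_\Lambda$ we have $e_\rho(v)\le e_\eps(u)$, because $\eps\le\rho$. Outside $\BB_\lambda$ this is at most $CK^k$, by \eqref{HL}. In $\BB_\Lambda$ we have $e_\rho(v)\le C\rho^{-k}$. Hence
\begin{equation}\label{sumE}
\sum_{Q\text{ active}}\frac{E_\rho(v;Q)}{|\ln\rho|}\le\LL':=\LL+\frac{C(K^na+a')}{|\ln\rho|}.
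\end{equation}
Since $|\nabla v|\le CH$, we also have
\begin{equation}\label{sump}
\sum_{Q\text{ active}}\int_Q|\nabla v|^p\le CK^pJ+C\int_{\BB_\lambda}H^p\le CK^na.
\end{equation}
Call an active cube \emph{good} if $\int_Q|\nabla v|^p\le M$ and $E_\rho(v;Q)\le M|\ln\rho|$, and \emph{bad} otherwise. The number of bad cubes is at most $C(K^na+\LL')/M$.

\medskip\noindent\emph{Step 3, Assembling the chain.} Let $U_Q$ be a smooth domain with $(1-\tau)Q\subset U_Q\subset Q$, the same for all cubes up to translation. We take $\rho=\rho_i$ with $i$ so large that Proposition~\ref{local} holds for this domain, $M$ and $\sigma$. It gives a chain $T_Q$ for each good cube. Set
\[
\varphi_Q(y)=\FF_{U_Q}(T_Q-\bS_y(w)).
\]
The maps $v$ and $w$ agree outside $\BB_\lambda$, and $\int_{\BB_\lambda}H^{k-1}\le a/K$ because $p>k-1$. So \eqref{flat} gives
\begin{equation}\label{sumF}
\sum_{Q\text{ good}}\int_{B^*}\varphi_Q\,dy\le J\sigma+C_\tau\int_{\BB_\lambda}H^{k-1}\le C_\tau(K^d\sigma+K^{-1})\,a.
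\end{equation}

Fix $y$. For each good cube, Lemma~\ref{cut} gives a cube $Q'$ between $(1-2\tau)Q$ and $(1-\tau)Q$, and chains with
\[
\partial R_Q=(T_Q-\bS_y(w))\res Q'+Y_Q,\qquad\MM(R_Q)\le2\varphi_Q(y),\qquad\MM(Y_Q)\le C\varphi_Q(y)/\tau.
\]
Let $T=\bS_y(w)+\sum\partial R_Q$. This is the sum of the chains $T_Q\res Q'+Y_Q$ and of the part of $\bS_y(w)$ outside the cubes $Q'$. Within $A_\ell$, that part lies in $\mathcal M$ or in bad cubes. Define
\[
\mathcal R(y)=\frac1\tau\sum_{Q\text{ good}}\varphi_Q(y)+\|\bS_y(w)\|\Big(\mathcal M\cup\bigcup_{Q\text{ bad}}Q\Big).
\]
By \eqref{lip}, Proposition~\ref{local} and \eqref{sumE},
\begin{equation}\label{Tbound}
\Psi^*(T;A_\ell)\le\LL'+CK^d\sigma a+C\mathcal R(y),\qquad\FF(T-\bS_y(w))\le\sum\MM(R_Q)\le2\mathcal R(y).
\end{equation}

\medskip\noindent\emph{Step 4, Choice of the parameters.} By \eqref{coarse}, \eqref{sumF} and the count of bad cubes,
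\[
\int_{B^*}\mathcal R\,dy\le C\tau a+C_\tau(K^{-1}+K^d\sigma)\,a+\frac{CK^k(K^na+\LL')}{M}.
\]
On at least half of $B^*$, the function $\mathcal R$ is at most twice its mean. We choose $\tau$ small, then $K$ large, $\sigma$ small, $M$ large, and finally $\rho=\rho_i<1/K$ small. In this way $\LL'-\LL$, $K^d\sigma a$ and the mean of $\mathcal R$ are all bounded by an arbitrarily small multiple of $\Theta$. The proposition now follows from \eqref{Tbound}.
\end{proof}

\subsection{Lower bound by slicing the scales}

\begin{proof}[Proof of Theorem~\ref{lb}]
We first extend $u_\eps$ to $\RR^n$. Take a ball $B_{r_0}\supset\overline\Omega$, and a map $w$ on $B_{r_0}\setminus\overline\Omega$ with trace $b$ on $\partial\Omega$ and constant trace $z_0\in\NN$ on $\partial B_{r_0}$. Choose $y$ such that $S_e=\bS_y(w)$ does not charge $\partial\Omega$. In each component of $B_{r_0}\setminus\overline\Omega$ we extend $u_\eps$ by the maps which Theorem~\ref{CO}(b) associates with $S_e$. Outside $B_{r_0}$ we set $u_\eps=z_0$.

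Then $\bS(u_\eps)\to\widehat S:=S+S_e$, and $\widehat S$ agrees with $S$ on $\overline\Omega$. Let $\Omega_\delta$ be the $\delta$-neighborhood of $\Omega$. Comparing parts (a) and (b) of Theorem~\ref{CO}, we find
\[
\limsup_{\eps\to0}\frac{E_\eps(u_\eps;\Omega_\delta\setminus\Omega)}{\lep}\le C\|S_e\|(\overline{\Omega_\delta}),
\]
which tends to $0$ with $\delta$. Replacing $A$ by $A\cap\Omega_\delta$, we see that it is enough to prove
\begin{equation}\label{goal}
\Psi^*(\widehat S;A)\le\liminf_{\eps\to0}\frac{E_\eps(u_\eps;A)}{\lep}
\end{equation}
for bounded open $A$, knowing that $E_\eps(u_\eps;\RR^n)\le M_0\lep$ for some $M_0$.

Fix $\eta\in(0,1)$, and take $K,\rho,c_0$ from Proposition~\ref{window}. They stay fixed as $\eps\to0$. A point $x$ belongs to $\BB_\lambda\setminus\BB_\Lambda$ exactly when $K\rho H(x)\le\lambda<H(x)$. By Fubini's theorem and \eqref{HL},
\begin{gather*}
\int_0^\infty\LL(\lambda)\frac{d\lambda}\lambda=\frac{|\ln(K\rho)|}{|\ln\rho|}E_\eps(u_\eps;A)\le E_\eps(u_\eps;A),\\
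\int_0^\infty a(\lambda)\frac{d\lambda}\lambda=\frac1{k-p}\int_{\RR^n}H^k\le CM_0\lep.
\end{gather*}
The interval $[\lep^2,\,c_0K\rho/\eps]$ has measure $(1+o(1))\lep$ with respect to $d\lambda/\lambda$. Hence it contains a level $\lambda=\lambda_\eps$ at which
\begin{equation}\label{level}
\LL(\lambda)+\eta\,\Theta(\lambda)\le\frac{E_\eps(u_\eps;A)}{\lep}+CM_0\eta+o(1).
\end{equation}
In particular $\Theta(\lambda_\eps)$ is bounded, while $\ell=K/\lambda_\eps\to0$.

Let $U$ be a ball containing $A$. By \eqref{flat} and \eqref{HL},
\[
\int_{B^*}\FF_U(\bS_y(u_\eps^\lambda)-\bS_y(u_\eps))\,dy\le C_U\int_{\BB_\lambda}H^{k-1}\le\frac{C_UM_0\lep}{\lambda_\eps}\to0.
\]
So in the set provided by Proposition~\ref{window} we may pick $y_\eps$ with $\FF_U(\bS_{y_\eps}(u_\eps^\lambda)-\widehat S)\to0$. The corresponding chains $T_\eps$ satisfy $\FF_U(T_\eps-\widehat S)\to0$.

Any open set $A'\Subset A$ is contained in $A_\ell$ for small $\eps$. By Corollary~\ref{lsc} and \eqref{level},
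\[
\Psi^*(\widehat S;A')\le\liminf_{\eps\to0}\Psi^*(T_\eps;A')\le\liminf_{\eps\to0}\frac{E_\eps(u_\eps;A)}{\lep}+CM_0\eta.
\]
Letting $A'\uparrow A$ and $\eta\to0$, we obtain \eqref{goal}.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{main}}

Let $V$ be a vortex. Choose a regular sequence along which $I_\eps(B,V)/\lep$ tends to its upper limit, so that this upper limit is $\omega_d\psi^*(V)$. Now take almost minimizers for $I_\eps(B,V)$ along a sequence which realizes the lower limit. By Theorem~\ref{CO}(a), their singular sets have a limit point $S\in\CC(B,V)$. Theorem~\ref{lb} and \eqref{ell} give
\[
\liminf_{\eps\to0}\frac{I_\eps(B,V)}{\lep}\ge\Psi^*(S)\ge\omega_d\psi^*(V)=\limsup_{\eps\to0}\frac{I_\eps(B,V)}{\lep}.
\]
Thus the limit \eqref{cell} exists. Every sequence is therefore regular, and $\psi^*=\psi$.

Projecting onto $P$ shows that each chain in $\CC(B,V)$ has mass at least $\omega_d|g|$. By Theorem~\ref{CO}, $\psi=|g|$ for the energy $E^0_\eps$, and so $c|g|\le\psi\le C|g|$ in general. The other properties of $\psi$ were proved in section 2.

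Part (a) follows from Theorems~\ref{CO}(a) and~\ref{lb}. Part (b) follows from (a) and Proposition~\ref{ub}, whose construction now applies to the whole family $\eps\to0$. Together they give the convergence of the infima and the minimality of $S$ in (c). Finally, by (a), any weak limit of the energy measures of almost minimizers dominates $\Psi(S;\cdot)$. The two measures have the same total mass, so they coincide. \qed

\section{The limit energy}

We first show that for convex integrands $\psi$ only depends on the energy of $\NN$-valued maps. Let $\mathcal T$ be the set of pairs $(z,\xi)$ such that $z\in\NN$ and the range of $\xi$ lies in $T_z\NN$.

\begin{prop}\label{tangent}
Let $(f,W)$ and $(f',W')$ satisfy (H1)--(H3) with the same $\NN$, and let $\psi,\psi'$ be their densities. If $f$ is continuous and convex in $\xi$, and $f'\le f$ on $\mathcal T$, then $\psi'\le\psi$.
\end{prop}

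\begin{proof}
Fix $\rho,\sigma>0$ and a unit cube $Q$. Consider the maps on $Q$ which are bounded by $C_0$ and have Lipschitz constant at most $C/\rho$. We claim that there is $\theta>0$ such that each such map $v$ admits another one, $\bar v$, with
\begin{gather*}
|\bar v-v|\le\sigma\rho^{k-1},\qquad\int_Q|\nabla\bar v|^p\le\int_Q|\nabla v|^p+1,\\
E'_\rho(\bar v;Q)\le E_\rho(v;Q)+C\rho^{-k}\,\big|\{\dist(v,\NN)>\theta\}\big|+1.
\end{gather*}
Otherwise, take counterexamples $v_j$ with $\theta_j\to0$, converging uniformly to some $\bar v$. Both $\int|\nabla v|^p$ and $E_\rho$ are lower semicontinuous along this sequence. By Fatou's lemma,
\[
|\{\bar v\notin\NN\}|\le\liminf_j|\{\dist(v_j,\NN)>\theta_j\}|.
\]
On $\{\bar v\in\NN\}$ we have $(\bar v,\nabla\bar v)\in\mathcal T$ a.e., so $e'_\rho(\bar v)\le e_\rho(\bar v)$. Elsewhere $e'_\rho(\bar v)\le C\rho^{-k}$. Hence $\bar v$ serves for some $v_j$, a contradiction.

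We now repeat the proof of Proposition~\ref{window}, with $c_0$ so small that $\{\dist(v,\NN)>\theta\}\subset\BB_\Lambda$ up to a null set. In each active cube we use $\bar v$ and $E'_\rho$ in place of $v$ and $E_\rho$. The estimates \eqref{sumE} and \eqref{sump} keep their form, since $J\le CK^da$ and $\rho^{-k}|\BB_\Lambda|\le a'$. So does \eqref{sumF}, since by \eqref{flat} the replacement costs at most $C_\tau\sigma$ per cube.

It follows that Theorem~\ref{lb} holds for the energy $E_\eps$ with $\Psi'$ on the left side. Applying it to the cell problem, and using \eqref{ell} for $\Psi'$, we get $\psi'\le\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nematic}]
The potential in \eqref{LdG} satisfies (H1) and (H2) with $k=2$ and $G=\mathbb Z_2$; see \cite{Can,CO2}. The difference of the terms multiplying $L_2$ and $L_3$ is a null Lagrangian. Changing $L_2,L_3$ with $L$ fixed thus adds to the energy a constant which depends only on the boundary datum.

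The elastic term is positive definite when $-L_1<L_3<2L_1$ and $6L_1+10L_2+L_3>0$ \cite{DG}. Since $3L_1+2L>0$, we can arrange this by taking $L_3$ slightly larger than $-L_1$. Call the resulting integrand $f$. Then Theorem~\ref{main} applies, and minimizers exist by the direct method.

For $O\in SO(3)$, the map $\bQ\mapsto O\bQ(O^T\cdot)O^T$ preserves the energy. It sends a nontrivial vortex along a line $P$ to a nontrivial vortex along $OP$. Therefore $\psi(g,P)$ equals a constant $\kappa$ for $g\ne0$, and $\Psi$ is $\kappa$ times the length. By Proposition~\ref{tangent}, $\kappa$ depends on $W$ only through $s_*$.

We turn to the lower bounds on $\kappa$. For the integrand $\frac\beta2|\nabla\bQ|^2$, the line tension is $\beta|g|=\frac\pi2\beta s_*^2$, as given by a shortest noncontractible geodesic in $\NN$. If $L\ge0$, we may take $L_3=0$ and compare with $\beta=L_1$, which gives $\kappa\ge\frac\pi2s_*^2L_1$.

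If $L\le0$, let $f_0$ be the integrand with $L_2=0$ and $L_3=L$. For $\bQ=s_*(\nu\otimes\nu-\frac13\mathrm{Id})$ we have
\[
|\nabla\bQ|^2=2s_*^2|\nabla\nu|^2,\qquad\partial_l\bQ_{ij}\partial_j\bQ_{il}=s_*^2\big(|\nabla\nu|^2-(\nu\cdot\curl\nu)^2\big).
\]
Hence, on $\mathcal T$,
\[
f_0=\frac{s_*^2}2\Big((2L_1+L)|\nabla\nu|^2-L(\nu\cdot\curl\nu)^2\Big)\ge\frac{2L_1+L}4|\nabla\bQ|^2.
\]
Let $q(z,\xi)$ be a continuous family of nonnegative quadratic forms in $\xi$, equal to $|\xi|^2$ for large $|z|$, whose zeros with $\xi\ne0$ are exactly those in $\mathcal T$. By compactness, $f_0+tq$ satisfies (H3) for large $t$. By Proposition~\ref{tangent}, $f$ and $f+tq$ have the same line tension. So do $f+tq$ and $f_0+tq$, which differ by a null Lagrangian. A last application of Proposition~\ref{tangent}, with $\beta=\frac12(2L_1+L)$, gives $\kappa\ge\frac\pi4s_*^2(2L_1+L)$.

For the upper bounds, let $V$ be a nontrivial vortex. We test \eqref{cell} with
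\[
V\,\min\Big\{1,\ \frac{|x''|}{\min\{\eps,1-|x|\}}\Big\},
\]
and obtain $\kappa\le\int_{S^1}f(V,\nabla V)$, the integral being over the unit circle normal to the line. We use the classical wedge and twist disclinations (see \cite{AD}), for which $\nu=(\cos\phi,\sin\phi,0)$. For such fields the null Lagrangian vanishes, and
\[
f=\frac{s_*^2}2\Big((2L_1+L)\big((\partial_1\phi)^2+(\partial_2\phi)^2\big)+2L_1(\partial_3\phi)^2\Big).
\]
The choice $\phi=\frac12\arg(x_1+ix_2)$ gives $\kappa\le\frac\pi4s_*^2(2L_1+L)$. The choice
\[
\phi=\frac12\arg\Big(\frac{x_1}{\sqrt{2L_1+L}}+\frac{ix_3}{\sqrt{2L_1}}\Big)
\]
gives $\kappa\le\frac\pi4s_*^2\sqrt{2L_1(2L_1+L)}$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Ration. Mech. Anal. 86 (1984).

\bibitem{ABS2} S. Alama, L. Bronsard and E. Sandier, \emph{Periodic minimizers of the anisotropic Ginzburg--Landau model}, Calc. Var. Partial Differential Equations 36 (2009).

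\bibitem{ABS} S. Alama, L. Bronsard and E. Sandier, \emph{Minimizers of the Lawrence--Doniach functional with oblique magnetic fields}, arXiv:1009.1600.

\bibitem{ABO} G. Alberti, S. Baldo and G. Orlandi, \emph{Variational convergence for functionals of Ginzburg--Landau type}, Indiana Univ. Math. J. 54 (2005).

\bibitem{ABCDP} R. Alicandro, A. Braides, M. Cicalese, L. De Luca and A. Piatnitski, \emph{Topological singularities in periodic media: Ginzburg--Landau and core-radius approaches}, arXiv:2012.12559.

\bibitem{AD} S. I. Anisimov and I. E. Dzyaloshinskii, \emph{A new type of disclination in liquid crystals and the stability of disclinations of various types}, Soviet Phys. JETP 36 (1973).

\bibitem{BPP} P. Bauman, J. Park and D. Phillips, \emph{Analysis of nematic liquid crystals with disclination lines}, Arch. Ration. Mech. Anal. 205 (2012).

\bibitem{BFM} G. Bouchitt\'e, I. Fonseca and L. Mascarenhas, \emph{A global method for relaxation}, Arch. Ration. Mech. Anal. 145 (1998).

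\bibitem{Can} G. Canevari, \emph{Line defects in the small elastic constant limit of a three-dimensional Landau--de Gennes model}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{CFW1} G. Canevari, H. Fu and W. Wang, \emph{Asymptotics of minimizers for Ginzburg--Landau-type functionals in high dimensions}, arXiv:2605.04442.

\bibitem{CFW2} G. Canevari, H. Fu and W. Wang, \emph{Singular limits for three-dimensional global minimizers of Ginzburg--Landau-type functionals: uniform estimates and singular sets}, arXiv:2606.27691.

\bibitem{CO1} G. Canevari and G. Orlandi, \emph{Topological singular set of vector-valued maps, I: Applications to manifold-constrained Sobolev and BV spaces}, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1712.10203.

\bibitem{CO2} G. Canevari and G. Orlandi, \emph{Topological singular set of vector-valued maps, II: $\Gamma$-convergence for Ginzburg--Landau type functionals}, Arch. Ration. Mech. Anal. 241 (2021); arXiv:2003.01354.

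\bibitem{CKP} S. Colbert-Kelly and D. Phillips, \emph{Analysis of a Ginzburg--Landau type energy model for smectic C* liquid crystals with defects}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem{CGMa} S. Conti, A. Garroni and R. Marziani, \emph{Line-tension limits for line singularities and application to the mixed-growth case}, arXiv:2207.01526.

\bibitem{CGMu} S. Conti, A. Garroni and S. M\"uller, \emph{Singular kernels, multiscale decomposition of microstructure, and dislocation models}, Arch. Ration. Mech. Anal. 199 (2011).

\bibitem{CL1} A. Contreras and X. Lamy, \emph{Singular perturbation of manifold-valued maps with anisotropic energy}, Anal. PDE 15 (2022).

\bibitem{CL2} A. Contreras and X. Lamy, \emph{A symmetry breaking phenomenon for anisotropic harmonic maps from a 2D annulus into $\mathbb S^1$}, arXiv:2311.15758.

\bibitem{DG} T. A. Davis and E. C. Gartland, \emph{Finite element analysis of the Landau--de Gennes minimization problem for liquid crystals}, SIAM J. Numer. Anal. 35 (1998).

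\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fed2} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970).

\bibitem{Fle} W. H. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966).

\bibitem{FM} I. Fonseca and S. M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. 23 (1992).

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{JS} R. L. Jerrard and H. M. Soner, \emph{The Jacobian and the Ginzburg--Landau energy}, Calc. Var. Partial Differential Equations 14 (2002).

\bibitem{Wh} B. White, \emph{Rectifiability of flat chains}, Ann. of Math. 150 (1999).

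\end{thebibliography}

\end{document}
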